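\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,bm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\step}[1]{\par\smallskip\noindent{\it #1}}
\newcommand{\fine}{\hfill$\square$\par\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Uniform hashing is optimal \\ when keys can be rearranged}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider hash tables in which keys draw their candidate cells from an arbitrary common distribution and are then arranged in the best possible way. We prove a lower bound on the cost of the arrangement, valid for every distribution and every table size, and we show that independent uniform choices attain it asymptotically. It follows that no way of choosing $k$ cells per key beats the load threshold of uniform cuckoo hashing. It also follows that no open addressing scheme has a smaller optimal average search cost than uniform probing, and we determine the limit of this cost. One step of the proof resembles the deterministic exploration strategies introduced for bootstrap percolation on the stochastic block model.
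\end{abstract}

\section{Introduction}

A multiple-choice hash table stores $m$ keys in $n$ cells, each of which holds at most $\ell$ keys. A hash function gives every key a random list of candidate cells, and a search inspects the cells of that list. There are two classical settings. In cuckoo hashing the list has a fixed length $k$, and one asks up to which load $m/n$ all the keys can be stored. In open addressing the list is an ordering of the whole table, and one asks how early in their lists the keys can be stored on average. In both settings the designer is free to choose the distribution of the list. The natural choice is the uniform one, and the problem addressed here is whether any other choice does better.

Cuckoo hashing was introduced in \cite{PR} and extended to $k\geq3$ choices in \cite{FPSS}. For uniform choices there is a sharp load threshold $\alpha^*(k,\ell)$. It was found in \cite{DGM,FP,FM} for $\ell=1$, in \cite{CSW,FR} for $k=2$, and in \cite{FKP,Lelarge} in general. For example, $\alpha^*(3,1)\approx0.9179$.

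Several other distributions have been analyzed. Double hashing has the same threshold \cite{MPW}. Overlapping windows of consecutive cells improve on disjoint windows \cite{LP,W18}. Lists of random length with uniform entries are studied in \cite{DGM,DR}. Closest to our work is the paper of Walzer \cite{W21}, who constructed spatially coupled distributions for which a greedy peeling algorithm succeeds at every load below $\alpha^*(k,\ell)$. Each of these results concerns a specific family, and none goes beyond the uniform threshold. They leave open whether some distribution does, and hence whether the construction of \cite{W21} is optimal. To our knowledge, the best bound valid for all distributions comes from counting cells that are named by too few keys, as in \cite{FPSS}. For $k=3$ and $\ell=1$ it gives $0.9405$.

For open addressing, Ullman \cite{Ullman} conjectured that uniform probing is asymptotically optimal, and Yao \cite{Yao} proved this when each key takes the first free cell of its list and is never moved. Non-greedy insertion without rearrangement is studied in \cite{FKK}. The optimal rearrangement of the keys was considered by Rivest \cite{Rivest} and by Gonnet and Munro \cite{GM}, whose simulations give about $1.83$ probes per search in a full table with uniform probing. Parviainen \cite{Parviainen} showed that this quantity is asymptotically between $\pi^2/6$ and $2$. We are not aware of a proof that it converges, or of an analogue of Yao's theorem for optimal arrangements.

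In this paper we settle both optimality questions. We treat them as instances of one assignment problem with independent and identically distributed keys, and we prove that, to first order, the uniform distribution minimizes the optimal cost. In particular, above $\alpha^*(k,\ell)$ every distribution leaves a positive fraction of the keys unplaced, except with exponentially small probability. For open addressing we obtain a variational formula for the limiting cost of uniform probing, and we show that it is a lower bound for all schemes.

Our method has a parallel in the analysis of bootstrap percolation on the stochastic block model by Torrisi, Garetto and Leonardi \cite{TGL}. They use the fact that the outcome of a monotone process with several communities does not depend on the order of exploration. This allows them to replace the natural, state-dependent exploration with a deterministic ``fluid strategy'', along which the activation counts form binomial chains in the sense of \cite{Scalia,JLTV}. Borrowing their terminology, we regard every cell as a community of its own. The monotone process is the rise of the prices of overdemanded cells, and the fluid strategy fixes in advance which fraction of the keys is charged each price. Communities of size one offer neither independence nor a law of large numbers. What replaces them is a one-sided fact: each chain is more variable than a Poisson variable with the same mean.

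Some ingredients are borrowed. The lattice structure of prices is classical \cite{Shapley,Topkis,Leonard}. The passage from size biasing to the convex order is a known device \cite{DLU}. For the matching upper bound we use the pinning idea of \cite{Montanari,CEGHR}. Our functional is of the type produced by the cavity method \cite{Aldous,Lelarge}, and for cuckoo hashing with uniform choices its value was computed in \cite{Lelarge}. A lower bound in the same spirit, for partition functions of attractive models, is due to Ruozzi \cite{Ruozzi}.

Our results have some limits. They concern lists that do not depend on the contents of the table. They compare distributions up to an error $o(n)$ in the total cost, so they do not say that uniform hashing is exactly optimal for each $n$.

Section \ref{sec:model} describes the model and its chain representation. Section \ref{sec:main} states the main results and outlines the ideas. Section \ref{sec:cons} gives numerical values and applications to other data structures. The proofs are collected in Section \ref{sec:proofs}.

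\section{The assignment model}\label{sec:model}

\subsection{Description of the model}

Fix integers $\ell,B\geq1$. The table has a set $V=\{1,\ldots,n\}$ of cells of capacity $\ell$. There is also a location $0$ of unlimited capacity, called the stash, and we put $V_0:=V\cup\{0\}$. A \emph{key} is a vector $\bc=(c_u)_{u\in V_0}$ with entries in $\{0,\ldots,B\}$, where $c_u$ is the cost of storing it at $u$. For a finite family $\cK=(\bc_i)_i$ of keys we set
\[
Z(\cK):=\min_\sigma\sum_i c_{i\sigma(i)},
\]
where $\sigma$ ranges over the maps from keys to $V_0$ which send at most $\ell$ keys to each cell. Adding a key increases $Z$ by an amount in $[0,B]$. We write $\cK+i$ and $\cK-i$ for the family with the key $i$ added or removed.

A \emph{price vector} is an element $\pi$ of $\{0,\ldots,B\}^V$, extended by $\pi_0:=0$. Its value is
\[
D_\cK(\pi):=\sum_i\min_{u\in V_0}(c_{iu}+\pi_u)-\ell\sum_{v\in V}\pi_v .
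\]
A \emph{pin} at $v$ is a key with cost $0$ at $v$ and cost $B$ everywhere else, the stash included. It contributes $\pi_v$ to $D_\cK(\pi)$. The following facts are essentially classical. We prove them in Subsection \ref{sub:props}.

\begin{Proposition}\label{prop:prices}
$(i)$ $Z(\cK)=\max_\pi D_\cK(\pi)$. Among the maximizers there are a componentwise largest one $\bp(\cK)$ and a componentwise smallest one $\bq(\cK)$.\\
$(ii)$ For every additional key $i$,
\[
Z(\cK+i)-Z(\cK)=\min_{u\in V_0}\big(c_{iu}+p_u(\cK)\big)\qquad\text{and}\qquad\bq(\cK+i)\leq\bp(\cK).
\]
$(iii)$ The vector $\bp(\cK)$ does not decrease if a key is added, if the stash cost of a key is increased, or if a key $i$ is replaced by pins, one at each cell $v$ with $c_{iv}<B$.
\end{Proposition}

We now describe how a cell $v$ is explored. Let $\ba=(a_i)_i$ have entries in $\{0,\ldots,B\}$. We denote by $\cK[\ba]$ the family on the table $V\setminus\{v\}$ in which the stash cost of key $i$ is replaced by $\min\{c_{i0},c_{iv}+a_i\}$. In words, cell $v$ has lost its capacity constraint, but key $i$ pays a toll $a_i$ to use it. Put
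\[
F(\ba):=Z(\cK[\ba]),\qquad F(a):=F(a,\ldots,a),\qquad N_a:=F(a+1)-F(a)\quad(0\leq a<B).
\]
Choose any order of the keys, and raise the tolls from $a$ to $a+1$ one key at a time. When the turn of key $i$ comes, the keys before it pay $a+1$ and the keys after it pay $a$. Let $\bp^{a,i}$ be the largest optimal price vector of $(\cK-i)[\ba]$ for these tolls, and define the mark
\begin{equation}\label{eq:xi}
\xi_a(i):=\ind\Big\{c_{iv}+a<\min_{u\in V_0\setminus\{v\}}\big(c_{iu}+p^{a,i}_u\big)\Big\}.
\end{equation}
Thus a key is marked if it still prefers $v$ to every alternative.

\begin{Proposition}\label{prop:chain}
For every cell $v$, every order of the keys and $0\leq a<B$,
\begin{gather}
N_a=\sum_i\xi_a(i),\label{eq:chain}\\
Z(\cK)=F(0)+\sum_{b=0}^{B-1}(N_b-\ell)_+,\label{eq:ZF}\\
p_v(\cK)>a\iff N_a\geq\ell,\qquad\quad q_v(\cK)>a\iff N_a\geq\ell+1.\label{eq:pq}
\end{gather}
\end{Proposition}

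\begin{Remark}\rm
The marks depend on the order, but their sum does not. This is the counterpart of the invariance of the final active set under a change of strategy in \cite{TGL}. Unlike the marks of \cite{TGL}, ours are not independent.
\end{Remark}

\subsection{Model assumptions}

A \emph{scheme} with $K$ probes is the joint law of a \emph{profile} $\bm\gamma=(\gamma_0,\gamma_1,\ldots,\gamma_K)\in\{0,\ldots,B\}^{K+1}$ and of cells $h_1,\ldots,h_K\in V$. It generates the key
\[
c_0:=\gamma_0,\qquad c_v:=\min\{\gamma_j:\ j\geq1,\ h_j=v\},\quad\text{where }\min\emptyset:=B.
\]
The scheme is \emph{uniform} if $h_1,\ldots,h_K$ are uniform on $V$ and independent of each other and of $\bm\gamma$. We denote by $Z_m$ the optimal cost of $m$ independent keys generated by a scheme. For a general scheme we assume nothing about the joint law, which may depend on $n$ in any way.

Let $\Po(y)$ be a Poisson variable with mean $y$, and set
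\[
Q_j(y):=P(\Po(y)\geq j),\qquad G(y):=E(\Po(y)-\ell)_+,\qquad g(x):=\sup_{y\geq0}\{xy-G(y)\}\quad(0\leq x\leq1).
\]
Since $G=yQ_\ell-\ell Q_{\ell+1}$ and $G'=Q_\ell$ is increasing, we have
\begin{equation}\label{eq:g}
g(Q_\ell(y))=\ell\,Q_{\ell+1}(y),\qquad g(1)=\ell .
\end{equation}
For $\ell=1$ this gives $g(x)=x+(1-x)\log(1-x)$.

A \emph{schedule} is a vector $\bx$ with $1\geq x_0\geq\ldots\geq x_{B-1}\geq0$. We put $x_a:=1$ for $a<0$. A schedule describes the law of a toll $X\in\{0,\ldots,B\}$ through $x_a=P(X>a)$. With independent copies $X_j$ of $X$, independent of $\bm\gamma$, define
\begin{gather}
\phi(\bx):=E\min\Big\{\gamma_0,\min_{1\leq j\leq K}(\gamma_j+X_j)\Big\}=E\sum_{s=0}^{\gamma_0-1}\prod_{j=1}^Kx_{s-\gamma_j},\label{eq:phi}\\
\Psi(\alpha):=\max_{\bx}\Big\{\alpha\,\phi(\bx)-\sum_{a=0}^{B-1}g(x_a)\Big\}.\label{eq:Psi}
\end{gather}
These quantities depend on the scheme only through the law of the profile. The function $\Psi$ is non-decreasing and Lipschitz. Table \ref{tab:not} lists the main symbols.

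\begin{table}[ht]
\centering
\caption{Main notation}\label{tab:not}
\smallskip
\begin{tabular}{|l|l|}
\hline
Symbol & Description\\
\hline
$n$, $m$, $\alpha$ & number of cells, number of keys, load\\
$\ell$, $B$ & capacity of a cell, largest cost\\
$Z$, $D$ & optimal cost, value of a price vector\\
$\bp$, $\bq$ & largest and smallest optimal price vectors\\
$\xi_a(i)$, $N_a$ & mark of key $i$ and number of marks at level $a$\\
$\bx$ & schedule (fluid strategy)\\
$G$, $g$ & mean Poisson excess over $\ell$, and its Legendre transform\\
$\Psi$ & limiting cost per cell, see \eqref{eq:Psi}\\
\hline
\end{tabular}
\end{table}

\section{Main results}\label{sec:main}

\subsection{Uniform cuckoo hashing: a quick review}

Let $k\geq2$ and $(k,\ell)\neq(2,1)$, and let each of $m\sim\alpha n$ keys choose $k$ cells uniformly at random. Let $y_*>0$ solve $y\,Q_\ell(y)=k\ell\,Q_{\ell+1}(y)$, and put
\begin{equation}\label{eq:known}
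\alpha^*(k,\ell):=\frac{y_*}{k\,Q_\ell(y_*)^{k-1}} .
\end{equation}
The probability that all the keys can be placed tends to $1$ if $\alpha<\alpha^*(k,\ell)$, and to $0$ if $\alpha>\alpha^*(k,\ell)$ \cite{CSW,FR,FKP,Lelarge}.

The intuition is that a cell is blocked when at least $\ell$ of the keys naming it have all their other cells blocked. If the table looks locally like a tree, the fraction $x$ of blocked cells should satisfy $x=Q_\ell(\alpha kx^{k-1})$. This is the equation for the critical points of $\alpha x^k-g(x)$. For a general distribution the table need not look like a tree, and cells need not resemble one another, so this reasoning does not apply.

\subsection{Optimality of uniform hashing}

A \emph{Poisson family} with intensity $w$ contains $\Po(w(\bc))$ copies of each key $\bc$, independently for different $\bc$. Everything rests on the following inequality, which has no error term.

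\begin{Theorem}\label{thm:ineq}
Let $\cK$ be a Poisson family with arbitrary intensity $w$. Let $X_1,\ldots,X_n$ be independent random variables with values in $\{0,\ldots,B\}$, and let $X_0:=0$. Then
\[
E\,Z(\cK)\ \geq\ \sum_{\bc}w(\bc)\,E\min_{u\in V_0}(c_u+X_u)\ -\ \sum_{v\in V}\sum_{a=0}^{B-1}g\big(P(X_v>a)\big).
\]
\end{Theorem}

\begin{Theorem}\label{thm:opt}
$(i)$ For all $n,m\geq1$, every scheme and every $t\geq0$,
\[
E\,Z_m\geq n\Psi(m/n)-\tfrac12B\sqrt m,\qquad
P\Big(Z_m\leq n\Psi(m/n)-\tfrac12B\sqrt m-t\Big)\leq \mathrm{e}^{-2t^2/(B^2m)}.
\]
$(ii)$ Fix $K$ and the law of the profile, and let $m/n\to\alpha\in(0,\infty)$. For the uniform scheme, $Z_m/n\to\Psi(\alpha)$ in mean and in probability.
\end{Theorem}

We first apply this to cuckoo hashing, where we also allow lists of random length. The keys receive independent copies of a random set $e\subseteq V$. The \emph{overflow} $W$ is the least number of keys that must be discarded so that every other key can be stored in a cell of its set. For real $\kappa\geq1$ write $\kappa=j+\theta$ with $j$ an integer and $0\leq\theta<1$, and put
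\begin{gather*}
f_\kappa(x):=(1-\theta)x^j+\theta x^{j+1},\\
\omega(\alpha):=\max_{0\leq x\leq1}\{\alpha f_\kappa(x)-g(x)\},\qquad
\alpha^*(\kappa,\ell):=\inf_{0<x\leq1}\frac{g(x)}{f_\kappa(x)} .
\end{gather*}
Note that $\omega(\alpha)>0$ if and only if $\alpha>\alpha^*(\kappa,\ell)$. We check in Subsection \ref{sub:thr} that this definition agrees with \eqref{eq:known} for integer $\kappa$.

\begin{Theorem}\label{thm:cuckoo}
For all $n,m\geq1$, every law of $e$ with $E|e|\leq\kappa$ and every $t\geq0$,
\[
P\Big(W\leq n\,\omega(m/n)-\tfrac12\sqrt m-t\Big)\leq\mathrm{e}^{-2t^2/m}.
\]
In particular, if $m/n\to\alpha>\alpha^*(\kappa,\ell)$, then the probability that all the keys can be placed is exponentially small in $n$, uniformly over these laws. If $e$ consists of $j$ or $j+1$ independent uniform cells, with probabilities $1-\theta$ and $\theta$, then $W/n\to\omega(\alpha)$ in probability whenever $m/n\to\alpha\in(0,\infty)$.
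\end{Theorem}

Next we consider open addressing, with $\ell=1$. Each of $m\leq n$ keys receives an independent random permutation of $V$ from a common law. Storing a key in the $j$th cell of its permutation costs $j$, and there is no stash. Let $C_{n,m}$ be the average cost per key of an optimal arrangement. For $0<\alpha\leq1$ put
\begin{equation}\label{eq:S}
S(\alpha):=\sup\Big\{1+\sum_{s\geq0}x_0x_1\cdots x_s-\frac1\alpha\sum_{a\geq0}\big(x_a+(1-x_a)\log(1-x_a)\big)\Big\},
\end{equation}
where the supremum is over the non-increasing, finitely supported sequences in $[0,1]$.

\begin{Theorem}\label{thm:open}
Let $m\leq n$ and $m/n\to\alpha\in(0,1]$. Then $S(\alpha)<\infty$, and for every sequence of laws of the permutation
\[
\liminf_{n\to\infty}E\,C_{n,m}\geq S(\alpha).
\]
For uniformly random permutations, $E\,C_{n,m}\to S(\alpha)$.
\end{Theorem}

\subsubsection{An informal description of the proofs}

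By \eqref{eq:ZF}, a cell raises its toll for as long as more than $\ell$ keys are marked. This rule depends on the whole table, and we cannot follow it. We therefore explore the cells in a fixed order and use a fluid strategy in its place: at level $a$ the toll is raised for a prescribed fraction $x_a$ of the keys, chosen independently of everything else. After this change the explored cell couples no keys, and the remaining keys are still a Poisson family.

At level $a$ the true rule contributes $(N_a-\ell)_+$ to the cost, while the fluid rule contributes at most $x_aEN_a$ on average. An additional key can only create further marks. Together with the Harris inequality, this gives $E(N_a-\ell)_+\geq G(EN_a)\geq x_aEN_a-g(x_a)$. Hence the change of strategy costs at most $g(x_a)$, whatever the value of $EN_a$. If the same schedule is used in all cells, the final bound no longer depends on where the keys point.

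For the uniform scheme we show that $N_a$ is asymptotically Poisson given the rest of the table. The bound is then attained at the schedule given by the empirical law of the prices.

\section{Analytical and numerical consequences}\label{sec:cons}

\subsection{Load thresholds}\label{sub:thr}

Let $\kappa=k\geq2$ be an integer with $(k,\ell)\neq(2,1)$. By \eqref{eq:g}, we must minimize $\ell Q_{\ell+1}(y)/Q_\ell(y)^k$ over $y>0$. The derivative of this ratio has the sign of $yQ_\ell(y)/Q_{\ell+1}(y)-k\ell$. The first term equals $E[\Po(y)\mid\Po(y)>\ell]$, which increases from $\ell+1$ to infinity. So the minimum is attained at $y_*$, and its value is \eqref{eq:known}.

Table \ref{tab:thr} compares Theorem \ref{thm:cuckoo} with the counting bound $\alpha\leq E\min\{\ell,\Po(k\alpha)\}$.

\begin{table}[ht]
\centering
\caption{Upper bounds on the load, valid for all distributions}\label{tab:thr}
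\smallskip
\begin{tabular}{|l|c|c|c|}
\hline
$(k,\ell)$ & $(3,1)$ & $(4,1)$ & $(2,2)$\\
\hline
counting bound & $0.9405$ & $0.9802$ & $1.8618$\\
Theorem \ref{thm:cuckoo} (attained) & $0.9179$ & $0.9768$ & $1.7940$\\
\hline
\end{tabular}
\end{table}

A family of sets is \emph{$\ell$-peelable} if it can be emptied by repeatedly choosing a cell that lies in at most $\ell$ of the remaining sets and deleting those sets. A peelable family has no overflow. For $k\geq2$, $(k,\ell)\neq(2,1)$ and every $\alpha<\alpha^*(k,\ell)$, Walzer \cite{W21} constructed a law on sets of at most $k$ cells under which $\alpha n$ independent sets are $\ell$-peelable with probability tending to one. By Theorem \ref{thm:cuckoo}, no law achieves this at a load above $\alpha^*(k,\ell)$, so his construction is optimal.

Similarly, consider an $m\times n$ matrix over any field, with independent and identically distributed rows having at most $k$ non-zero entries. Its rank is at most $m-W$, where $W$ is the overflow of the supports for $\ell=1$. So its rows are linearly dependent with high probability if $m/n\to\alpha>\alpha^*(k,1)$.

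\subsection{Retrieval data structures}

The exponential bound allows the hash function to be adapted to the keys. A \emph{retrieval structure} stores an arbitrary $r$-bit value for each of $m$ keys from a universe $U$, where the set of keys is arbitrary too. Suppose that it uses $n$ words of $\ell r$ bits and a side memory of $s$ bits. A query reads the side memory, and then at most $k$ words whose addresses depend only on the key and on the side memory. The decoding rule is arbitrary.

\begin{Corollary}\label{cor:retr}
For every $\alpha>\alpha^*(k,\ell)$ there is $\delta>0$ such that, for all large $n$, every such structure with $m=\lceil\alpha n\rceil$ and $|U|\geq n/\delta$ has $s\geq\delta n$.
\end{Corollary}

\subsection{Full tables}

In \eqref{eq:S} take $\alpha=1$ and
\[
\bx=(0.999,\,0.998,\,0.996,\,0.99,\,0.97,\,0.93,\,0.85,\,0.7,\,0.48,\,0.23,\,0.05,\,0,\ldots).
\]
The two sums are $7.40846\ldots$ and $6.57839\ldots$, so $S(1)>1.83$. Hence, in a large full table, every open addressing scheme needs more than $1.83$ probes per successful search on average, however the keys are arranged. This value agrees with the simulations of \cite{GM,Parviainen} for uniform probing. We have no closed form for $S(1)$, and we do not prove a matching numerical upper bound.

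\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

We use two standard facts about a Poisson process $\Pi$ with finite intensity measure $\mu$ \cite[Theorems 4.1 and 20.4]{LastPenrose}. The first is the Mecke equation
\[
E\sum_{i\in\Pi}f(i,\Pi-i)=\int Ef(i,\Pi)\,\mu(\mathrm di),\qquad f\geq0.
\]
The second is the Harris inequality: two bounded functions of $\Pi$ which do not decrease when points are added have non-negative covariance.

We also need two lemmas, which are proved in Subsection \ref{sub:lemmas}.

\begin{Lemma}\label{le:convex}
Let $N$ be a non-negative integer random variable with mean $\lambda<\infty$. Suppose that $E[N\psi(N)]\geq\lambda E\psi(N+1)$ for every non-decreasing function $\psi$ with values in $[0,1]$. Then $E(N-\ell)_+\geq G(\lambda)$.
\end{Lemma}

\begin{Lemma}\label{le:last}
In open addressing with uniform permutations, let $Z^\infty_m:=mC_{n,m}$ and $Z_0^\infty:=0$. There is an absolute constant $A$ such that
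\[
E\big[Z^\infty_{n-j+1}-Z^\infty_{n-j}\big]\leq A\log^2(\mathrm en/j),\qquad1\leq j\leq n.
\]
\end{Lemma}

\subsection{Proof of Theorem \ref{thm:ineq}}

We divide the proof into three steps.

\step{Step 1: the fluid strategy.} Fix a cell $v$ and put $x_a:=P(X_v>a)$. Give each key $i$ an independent copy $X_{iv}$ of $X_v$, and let $\cK':=\cK[(X_{iv})_i]$. By the marking theorem, $\cK'$ is a Poisson family on the table $V\setminus\{v\}$. We shall prove that
\begin{equation}\label{eq:one}
E\,Z(\cK)\geq E\,Z(\cK')-\sum_{a=0}^{B-1}g(x_a).
\end{equation}
Applying \eqref{eq:one} to the cells $1,\ldots,n$ in turn leaves a table without cells, in which key $i$ has stash cost $\min_{u\in V_0}(c_{iu}+X_{iu})$, with $X_{i0}:=0$. The optimal cost is then the sum of the stash costs, and the theorem follows.

To order the keys, give them independent uniform labels in $[0,1]$. The labelled keys form a Poisson process $\Pi$, whose intensity we call $\mu$. The tolls $X_{iv}$ are not part of $\Pi$.

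\step{Step 2: the cost of the fluid strategy.} Put
\[
N'_a:=F\big((\min\{a+1,X_{iv}\})_i\big)-F\big((\min\{a,X_{iv}\})_i\big),
\qquad\text{so that}\qquad Z(\cK')=F(0)+\sum_{a=0}^{B-1}N'_a.
\]
We compute $N'_a$ by raising the tolls one at a time, in the order of the labels. Only the keys with $X_{iv}>a$ have their toll raised. By Proposition \ref{prop:prices}$(ii)$, the increment due to such a key is the indicator in \eqref{eq:xi}, evaluated with the current tolls of the other keys. These tolls are no larger than those that define $\bp^{a,i}$. So, by Proposition \ref{prop:prices}$(iii)$, the increment is at most $\xi_a(i)$. The marks are functions of $\Pi$ alone, and therefore \eqref{eq:chain} gives
\begin{equation}\label{eq:fluid}
EN'_a\leq E\sum_i\ind\{X_{iv}>a\}\,\xi_a(i)=x_a\,EN_a .
\end{equation}

\step{Step 3: comparison with a Poisson variable.} Fix $a$, and write $\xi_a(i)=\xi(i,\Pi-i)$ and $N_a=N(\Pi)$. By Proposition \ref{prop:prices}$(iii)$, $\xi(i,\cdot)$ does not decrease when points are added. Hence, by \eqref{eq:chain}, for a new labelled key $i$,
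\[
N(\Pi+i)\geq N(\Pi)+\xi(i,\Pi).
\]
In particular $N$ does not decrease when points are added. Let $\psi$ be non-decreasing with values in $[0,1]$. Using the Mecke equation, the last display, the Harris inequality and the Mecke equation again, we get
\begin{align*}
E[N\psi(N)]&=\int E\big[\xi(i,\Pi)\,\psi(N(\Pi+i))\big]\,\mu(\mathrm di)
\geq\int E\big[\xi(i,\Pi)\,\psi(N(\Pi)+1)\big]\,\mu(\mathrm di)\\
&\geq E\psi(N+1)\int E\xi(i,\Pi)\,\mu(\mathrm di)=EN\cdot E\psi(N+1).
\end{align*}
By Lemma \ref{le:convex}, the definition of $g$ and \eqref{eq:fluid},
\[
E(N_a-\ell)_+\geq G(EN_a)\geq x_aEN_a-g(x_a)\geq EN_a'-g(x_a).
\]
Summing over $a$ and using \eqref{eq:ZF}, we obtain \eqref{eq:one}. \fine

\subsection{Proof of Theorem \ref{thm:opt}}

\noindent{\it Proof of $(i)$.} Fix a schedule $\bx$, and let all the $X_v$ have the law that it describes. For a key generated by the scheme and $0\leq s<\gamma_0$,
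\[
P\Big(\min_{u\in V_0}(c_u+X_u)>s\ \Big|\ \bm\gamma,h_1,\ldots,h_K\Big)=\prod_{v\in V}x_{s-c_v}\geq\prod_{j=1}^Kx_{s-\gamma_j}.
\]
Indeed, a cell with $c_v=B$ contributes the factor $1$, and the other cells contribute factors $x_{s-\gamma_j}$ with distinct indices $j$. So, by Theorem \ref{thm:ineq} and \eqref{eq:phi}, the mean cost of $\Po(m)$ keys is at least $m\phi(\bx)-n\sum_ag(x_a)$. This mean cost exceeds $EZ_m$ by at most $B\,E(\Po(m)-m)_+\leq\frac12B\sqrt m$, which proves the first inequality. Replacing one key changes $Z_m$ by at most $B$, so the second one follows from the bounded differences inequality \cite{McD}.

\medskip
\noindent{\it Proof of $(ii)$.} By $(i)$ and the bounded differences inequality, it suffices to prove that $\limsup EZ_m/n\leq\Psi(\alpha)$. At the price of an error $o(n)$, we replace the $m$ keys by a Poisson process $\Pi$ of uniform keys with mean number $\alpha n$.

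Let $\tau:=\lceil\sqrt n\,\rceil$, and let $T$ be uniform on $\{0,\ldots,\tau-1\}$. Let $\cK$ consist of $\Pi$ and of $T$ pins at independent uniform cells. Then $Z(\Pi)\leq Z(\cK)$. Define the random schedule
\[
\hat x_a:=\frac1n\,|\{u\in V:\ p_u(\cK)>a\}|,
\]
and fix a cell $v$. We proceed in three steps.

\step{Step 1: the cost in terms of the prices.} By Proposition \ref{prop:prices}$(i)$ and $(ii)$,
\[
Z(\cK)=D_\cK(\bq(\cK))\leq B\tau+\sum_{i\in\Pi}\min_{u\in V_0}\big(c_{iu}+p_u(\cK-i)\big)-\ell\sum_{u\in V}q_u(\cK).
\]
Given $\cK$, the prices at the probes of a new uniform key are independent, with the law described by $\hat\bx$. So the Mecke equation and the symmetry between the cells give
\begin{equation}\label{eq:up}
\frac1nE\,Z(\cK)\leq\alpha E\phi(\hat\bx)-\sum_{a=0}^{B-1}\ell\,P(q_v(\cK)>a)+o(1).
\end{equation}

\step{Step 2: the marks at $v$ are nearly Poisson.} Put $V':=V\setminus\{v\}$. Let $\cJ$ be the set of keys of $\Pi$ with a probe equal to $v$. Its size $J$ is Poisson with mean at most $\alpha K$. Let $\cK^0$ consist of the other keys of $\Pi$ and of the $T$ pins, where any pin at $v$ is moved to an independent uniform cell of $V'$. Then $\cK^0$ and $\cJ$ are independent, and $\cK=\cK^0+\cJ$ with probability at least $1-\tau/n$. We regard $\cK^0$ as a family on $V'$, put $\bp^0:=\bp(\cK^0)$, and let $\hat x_a^0$ be the fraction of the cells of $V'$ with $p^0_u>a$.

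The expected average price on $V'$ is a non-decreasing function of the number of uniform pins, with values in $[0,B]$. Averaging over $T$ and telescoping, we see that $j$ further uniform pins raise it by at most $jB/\tau$. Prices are integers, so
\begin{equation}\label{eq:pin}
\text{$j$ further uniform pins change, on average, a fraction at most $jB/\tau$ of the prices $p^0_u$.}
\end{equation}

Condition on $J$, on the profiles of the keys of $\cJ$, and on which of their probes equal $v$. Their remaining probes, at most $KJ$ in number, are independent and uniform on $V'$. Suppose that $\cK=\cK^0+\cJ$. The keys of $\cK^0$ have cost $B$ at $v$, so they are never marked and are not affected by tolls. Let $i\in\cJ$. By Proposition \ref{prop:prices}$(iii)$, every vector $\bp^{a,i}$ lies between $\bp^0$ and the price vector of $\cK^0$ with pins added at the remaining probes of $\cJ-i$. The remaining probes of $i$ are independent of both these vectors. By \eqref{eq:pin}, the probability that the two vectors differ at a remaining probe of $i$, for some $i\in\cJ$, is at most $E[(KJ)^2]B/\tau=o(1)$. Therefore, with probability $1-o(1)$, for all $a$,
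\begin{equation}\label{eq:N0}
N_a=N^0_a:=\Big|\Big\{i\in\cJ:\ c_{iv}+a<\min_{u\in V_0\setminus\{v\}}(c_{iu}+p^0_u)\Big\}\Big| .
\end{equation}
Given $\cK^0$, the variable $N^0_a$ counts the points of a Poisson process in a fixed set. So it is Poisson, with some mean $\Lambda_a=\Lambda_a(\cK^0)$.

In the same way, on the table $V$, the vector $\bp(\cK)$ lies between the price vector of $\cK^0$ and that of $\cK^0$ with pins added at all the probes of $\cJ$. For these two families $D(\pi)$ is the sum of a function of $\pi_v$ and a function of the other prices, so their prices on $V'$ can be computed on the table $V'$. Hence \eqref{eq:pin} also gives
\begin{equation}\label{eq:xx0}
E|\hat x_a-\hat x_a^0|\to0 .
\end{equation}

\step{Step 3: conclusion.} Fix $M>0$, and let $y(x):=\min\{M,Q_\ell^{-1}(x)\}$, with $y(1):=M$. This is a continuous function on $[0,1]$. By \eqref{eq:g} and the definition of $g$,
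\[
\ell\,Q_{\ell+1}(\Lambda_a)=g(Q_\ell(\Lambda_a))\geq y(\hat x_a^0)\,Q_\ell(\Lambda_a)-G(y(\hat x^0_a)).
\]
Take expectations and use \eqref{eq:pq}, \eqref{eq:N0} and \eqref{eq:xx0}. We obtain
\begin{align*}
\ell\,P(q_v(\cK)>a)&\geq E\big[y(\hat x^0_a)\ind\{N_a^0\geq\ell\}-G(y(\hat x_a^0))\big]-o(1)\\
&=E\big[y(\hat x_a)\ind\{p_v(\cK)>a\}-G(y(\hat x_a))\big]-o(1)\\
&=E\big[y(\hat x_a)\,\hat x_a-G(y(\hat x_a))\big]-o(1),
\end{align*}
where the last line follows from the symmetry between the cells. For $x\leq Q_\ell(M)$ we have $xy(x)-G(y(x))=g(x)$. For larger $x$ this expression is at least $\ell Q_{\ell+1}(M)$, while $g(x)\leq\ell$. So it is always at least $g(x)-\varepsilon_M$, where $\varepsilon_M:=\ell(1-Q_{\ell+1}(M))$. Substituting in \eqref{eq:up},
\[
\frac1nE\,Z(\cK)\leq E\Big[\alpha\phi(\hat\bx)-\sum_{a=0}^{B-1}g(\hat x_a)\Big]+B\varepsilon_M+o(1)\leq\Psi(\alpha)+B\varepsilon_M+o(1).
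\]
Letting $n\to\infty$ and then $M\to\infty$ completes the proof. \fine

\subsection{Proofs of Theorem \ref{thm:cuckoo} and Corollary \ref{cor:retr}}

\noindent{\it Proof of Theorem \ref{thm:cuckoo}.} Take $B=1$, $K=n$ and $\gamma_0=1$. Let the first $|e|$ probes list the cells of $e$ and have $\gamma_j=0$, and let the other probes have $\gamma_j=1$. Then $Z_m=W$ and $\phi(x)=Ex^{|e|}$. For fixed $x\in[0,1]$, the piecewise linear interpolation of the sequence $(x^j)_{j\geq0}$ is convex and non-increasing, and its value at $\kappa$ is $f_\kappa(x)$. By Jensen's inequality $\phi\geq f_\kappa$, and hence $\Psi\geq\omega$. The tail bound now follows from Theorem \ref{thm:opt}$(i)$. For the last statement, apply Theorem \ref{thm:opt}$(ii)$ with $K=j+1$ and the profile for which $\phi=f_\kappa$. \fine

\noindent{\it Proof of Corollary \ref{cor:retr}.} Let $\omega:=\omega(\alpha)>0$, with $\kappa=k$, and suppose that $s<\delta n$. Draw $m$ keys independently and uniformly from $U$. For each content of the side memory, their address sets are independent and identically distributed. By Theorem \ref{thm:cuckoo}, for large $n$ their overflow exceeds $\omega n/2$, except with probability $\exp(-\omega^2n^2/(8m))$. The mean number of repeated draws is at most $m^2/(2|U|)$.

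So, if $\delta$ is small, there is an outcome with at most $\omega n/4$ repeated draws in which the overflow exceeds $\omega n/2$ for all $2^s$ contents. Replace the repeated draws by unused keys. We get $m$ distinct keys whose overflow is at least $\omega n/4$ for every content.

By Proposition \ref{prop:prices}$(i)$ with $B=1$, for every content there is a set $R$ of words such that at least $\ell|R|+\omega n/4$ keys read only words of $R$. The answers to these keys take at most $2^{\ell r|R|}$ joint values. Hence the structure represents at most $2^{s+r(m-\omega n/4)}$ assignments of values to our $m$ keys. If $\delta<\omega/4$, this is less than $2^{rm}$, a contradiction. \fine

\subsection{Proof of Theorem \ref{thm:open}}

\step{Step 1: the lower bound.} Fix $B\geq2$. Consider the scheme in which $h_1,\ldots,h_{B-1}$ are the first cells of the permutation, $\gamma_j=j$ for $j\geq1$, and $\gamma_0=B$. Denote its optimal cost by $Z^{(B)}_m$, and its functional \eqref{eq:Psi} by $\Psi_B$. All costs have been truncated at $B$, so $mC_{n,m}\geq Z_m^{(B)}$. By \eqref{eq:phi},
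\[
\phi(\bx)=1+\sum_{s=0}^{B-2}x_0\cdots x_s,
\]
and so $\Psi_B(\alpha)\uparrow\alpha S(\alpha)$ as $B\to\infty$. Theorem \ref{thm:opt}$(i)$ now gives $\liminf EC_{n,m}\geq S(\alpha)$.

From now on the permutations are uniform. Lemma \ref{le:last} gives $EZ^\infty_m=O(n)$, and therefore $S(\alpha)<\infty$.

\step{Step 2: removing the last keys.} Fix $\delta\in(0,1/2)$ and put $m':=\min\{m,\lfloor(1-\delta)n\rfloor\}$. By Lemma \ref{le:last},
\begin{equation}\label{eq:lastkeys}
EZ^\infty_m-EZ^\infty_{m'}\leq A\sum_{j\leq\delta n+1}\log^2(\mathrm en/j)=O\big(n\,\delta\log^2(\mathrm e/\delta)\big)+o(n).
\end{equation}

\step{Step 3: truncation.} The untruncated problem is a case of our model, with largest cost and stash cost equal to $n+1$. Indeed, such a stash is never used when there are at most $n$ keys. Let $\cK$ be the family of the first $m'$ untruncated keys, and put $\beta_i:=\min_u(c_{iu}+q_u(\cK))$. Evaluating the truncated problem at the prices $\min\{q_u(\cK),B\}$, we get
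\[
Z^{(B)}_{m'}\geq\sum_i\min\{\beta_i,B\}-\sum_{v\in V}q_v(\cK)=Z^\infty_{m'}-\sum_i(\beta_i-B)_+ .
\]
By Proposition \ref{prop:prices}$(ii)$, $\beta_i\leq Z(\cK)-Z(\cK-i)$. This is at most the position, in the permutation of $i$, of the first cell left free by an optimal arrangement of $\cK-i$. At least $\delta n$ cells are free, so $P(\beta_i>t)\leq(1-\delta)^t$ for every integer $t\geq0$. Consequently
\begin{equation}\label{eq:trunc}
EZ^\infty_{m'}\leq EZ^{(B)}_{m}+n(1-\delta)^B/\delta .
\end{equation}

The first $B-1$ cells of a uniform permutation can be coupled with independent uniform cells so that they differ with probability at most $B^2/n$. This changes $EZ^{(B)}_m$ by $O(B^3)$. So Theorem \ref{thm:opt}$(ii)$ gives $EZ_m^{(B)}/n\to\Psi_B(\alpha)\leq\alpha S(\alpha)$. Combine this with \eqref{eq:lastkeys} and \eqref{eq:trunc}, and let first $n\to\infty$, then $B\to\infty$, and finally $\delta\to0$. We obtain $\limsup EC_{n,m}\leq S(\alpha)$. \fine

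\subsection{Proofs of Propositions \ref{prop:prices} and \ref{prop:chain}}\label{sub:props}

\noindent{\it Proof of Proposition \ref{prop:prices}$(i)$.} The assignment problem is a transportation problem with integer data. By linear programming duality and total unimodularity, $Z(\cK)$ is the maximum of $D_\cK$ over non-negative integer prices. Lowering a price above $B$ to $B$ changes no key term, because $c_{i0}\leq B$. So prices in $\{0,\ldots,B\}$ suffice.

Write $\vee$ and $\wedge$ for the componentwise maximum and minimum. For vectors $z,z'$ indexed by $V_0$,
\begin{equation}\label{eq:super}
\min_u(z\vee z')_u+\min_u(z\wedge z')_u\geq\min_uz_u+\min_uz'_u .
\end{equation}
Indeed, the second term on the left is the smaller of the two terms on the right, and the first is at least the larger. It follows that $D_\cK(\pi\vee\pi')+D_\cK(\pi\wedge\pi')\geq D_\cK(\pi)+D_\cK(\pi')$. Hence the set of maximizers is closed under $\vee$ and $\wedge$.

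\medskip
\noindent{\it Proof of \eqref{eq:ZF} and \eqref{eq:pq}.} By $(i)$, applied on the table $V\setminus\{v\}$,
\[
F(a)-\ell a=\max\{D_\cK(\pi):\ \pi_v=a\}.
\]
Moreover, $F(a)$ is a minimum over arrangements of affine functions of $a$. So it is concave, and $N_a$ is non-increasing. Maximizing $F(a)-\ell a$ over $a\in\{0,\ldots,B\}$ gives \eqref{eq:ZF}. The largest maximizer is $p_v(\cK)=|\{a:N_a\geq\ell\}|$ and the smallest is $q_v(\cK)=|\{a:N_a\geq\ell+1\}|$, which gives \eqref{eq:pq}.

\medskip
\noindent{\it Proof of Proposition \ref{prop:prices}$(ii)$.} Since $N_a$ is an integer, the same computation shows that, for every cell $v$,
\[
\max_\pi\{D_\cK(\pi)+\pi_v\}=F(0)+\sum_{a=0}^{B-1}(N_a-\ell+1)_+=Z(\cK)+p_v(\cK).
\]
For every $u\in V_0$ we have $D_{\cK+i}(\pi)\leq D_\cK(\pi)+c_{iu}+\pi_u$. Therefore
\[
Z(\cK+i)\leq Z(\cK)+\min_{u\in V_0}(c_{iu}+p_u(\cK))=D_{\cK+i}(\bp(\cK))\leq Z(\cK+i).
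\]
This proves the identity. It also shows that $\bp(\cK)$ is a maximizer for $\cK+i$, whence $\bq(\cK+i)\leq\bp(\cK)$.

\medskip
\noindent{\it Proof of Proposition \ref{prop:prices}$(iii)$.} Let $\cK'$ be the modified family. It suffices to show that, for all $\pi$ and $\pi'$,
\begin{equation}\label{eq:topkis}
D_{\cK'}(\pi\vee\pi')+D_\cK(\pi\wedge\pi')\geq D_{\cK'}(\pi')+D_\cK(\pi).
\end{equation}
Indeed, with $\pi=\bp(\cK)$ and $\pi'=\bp(\cK')$, this implies that $\pi\vee\pi'$ is a maximizer for $\cK'$, so that $\pi\leq\pi'$.

If a stash cost is increased, \eqref{eq:topkis} follows from \eqref{eq:super}, with the stash cost as coordinate $0$. Adding a key amounts to increasing its stash cost from $0$, since a key with stash cost $0$ contributes nothing to $D$. Finally, suppose that key $i$ is replaced by pins at the cells of $e:=\{v\in V:c_{iv}<B\}$. The term of $i$ in $D_\cK$ depends only on the prices in $e$, and it is $1$-Lipschitz in each of them. So, in passing from $\pi$ to $\pi\wedge\pi'$, it decreases by at most
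\[
\sum_{v\in e}\big(\pi_v-(\pi\wedge\pi')_v\big)=\sum_{v\in e}\big((\pi\vee\pi')_v-\pi'_v\big).
\]
This is exactly what the pins gain in passing from $\pi'$ to $\pi\vee\pi'$. The other keys are handled by \eqref{eq:super}.

\medskip
\noindent{\it Proof of \eqref{eq:chain}.} By Proposition \ref{prop:prices}$(ii)$, when the turn of key $i$ comes, $F$ depends on its toll $a_i$ only through the term
\[
\min\Big\{c_{iv}+a_i,\ \min_{u\in V_0\setminus\{v\}}(c_{iu}+p^{a,i}_u)\Big\}.
\]
All the quantities are integers, so raising $a_i$ from $a$ to $a+1$ increases this term by $\xi_a(i)$. Summing over the keys gives \eqref{eq:chain}. \fine

\subsection{Proofs of Lemmas \ref{le:convex} and \ref{le:last}}\label{sub:lemmas}

\noindent{\it Proof of Lemma \ref{le:convex}.} For $0\leq s\leq1$ and $j\geq1$ put
\begin{align*}
H(s)&:=E\big(\Bin(N,s)+\Po(\lambda(1-s))-\ell\big)_+,\\
\psi_s(j)&:=P\big(\Bin(j-1,s)+\Po(\lambda(1-s))\geq\ell\big),
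\end{align*}
where the binomial and Poisson variables are independent, and put $\psi_s(0):=0$. The function $\psi_s$ is non-decreasing, with values in $[0,1]$. Given $N$, the derivative in $s$ of the expectation that defines $H$ is $N\psi_s(N)-\lambda\psi_s(N+1)$. Its modulus is at most $N+\lambda$, so
\[
H'(s)=E[N\psi_s(N)]-\lambda E\psi_s(N+1)\geq0 .
\]
Hence $E(N-\ell)_+=H(1)\geq H(0)=G(\lambda)$. \fine

\noindent{\it Proof of Lemma \ref{le:last}.} Fix an optimal arrangement of the first $m=n-j$ keys. If $j\geq n/8$, the next key meets a free cell after at most $8$ probes on average, and we are done. So let $j<n/8$, and put $d:=\lceil8\log(\mathrm en/j)\rceil$.

Let $\mathcal E$ be the following event: for every $s$ with $j\leq s\leq n/8$, every set of $s$ cells is met by the first $d$ probes of at least $2s$ of the $m$ keys. Since $m-2s\geq5n/8$,
\[
P(\mathcal E^c)\leq\sum_{s}\binom ns\binom m{2s}\Big(1-\frac sn\Big)^{d(m-2s)}
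\leq\sum_s\Big(\frac{\mathrm en}s\Big)^{3s}\mathrm e^{-5ds/8}\leq\sum_s\Big(\frac s{\mathrm en}\Big)^{2s}=O(1/n).
\]
The next key can always be stored at cost at most $n$, so $\mathcal E^c$ contributes $O(1)$ to the expectation.

Let $\bp$ be the largest optimal price vector of the $m$ keys, with stash cost $n+1$, and let $L_t:=\{v\in V:p_v\leq t\}$. By complementary slackness, free cells have price $0$, so $|L_0|\geq j$. For the same reason, a key $i$ stored at $v$ satisfies $c_{iv}+p_v\leq c_{iu}+p_u$ for all $u$. Thus a key with one of its first $d$ probes in $L_t$ is stored in $L_{t+d}$. On $\mathcal E$, it follows that $|L_{t+d}|\geq2|L_t|$ as long as $|L_t|\leq n/8$. Hence $|L_t|>n/8$ for $t:=d\lceil\log_2(n/j)\rceil$.

By Proposition \ref{prop:prices}$(ii)$, the next key increases the cost by at most $t$ plus the position of its first probe in $L_t$. On $\mathcal E$, the conditional mean of this quantity is at most $t+8=O(\log^2(\mathrm en/j))$. \fine

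\end{document}
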